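\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz-cd}

\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Ab}{\mathbb{A}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Bbar}{\overline{B}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Tors}{Tors}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{thm}{Theorem}[subsection]
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\title{Arithmetic Fracture of Flat Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we prove a converse to the Chern--Weil vanishing theorem. A real
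vector bundle acquires a flat connection after pullback along an acyclic map if
and only if its rational Pontryagin classes vanish, whatever the rank of the
bundle and the dimension of the base. The corresponding statement holds for
principal bundles of compact and of complex reductive groups. These statements
are predicted by Milnor's conjecture on Lie groups made discrete, and we prove
them without assuming it. The main step is to show that $BG^\delta \to BG$ has
a section after $p$-completion. As applications, we find the homotopy groups of
$S^3$ inside the unstable algebraic $K$-theory of $\Cb$, realize all rational
values of the Cheeger--Simons classes, and construct homology spheres with flat
tangent bundle in every dimension at least five.
\end{abstract}

\tableofcontents

\section{Introduction}

It is much easier to show that a bundle has no flat connection than to show that
it has one. The standard tool for the first task is Chern--Weil theory. The real
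Pontryagin classes of a vector bundle are polynomials in the curvature, so they
vanish if the bundle is flat. For a compact or complex reductive structure group,
all real characteristic classes vanish for the same reason
\cite{KT,Dupont}. The Euler class of a flat vector bundle need not vanish, as
Milnor discovered \cite{Milnor58}, and torsion classes need not vanish either.

What other obstructions are there? Some come from the fundamental group of the
base. A flat bundle over a simply connected space is trivial, and Milnor's
inequality bounds the Euler number of a flat plane bundle over a surface in terms
of the genus. We can set these aside by allowing ourselves to replace the base
$X$ by a space $X'$ with an \emph{acyclic} map $X' \to X$. This enlarges the
fundamental group, but it leaves every homology theory unchanged, and it never
identifies two non-isomorphic bundles. We will call a bundle \emph{homologically
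flat} if it becomes flat after such a replacement. Our problem is to decide
whether every bundle which passes the Chern--Weil test is homologically flat.

This is a question about the map $BG^\delta \to BG$, where $G^\delta$ is the Lie
group $G$ made discrete. Milnor \cite{Milnor83} conjectured that this map is an
isomorphism on homology with finite coefficients; see also Friedlander and Mislin
\cite{FM}. His conjecture would rule out all torsion obstructions to homological
flatness. Milnor proved it when the identity component of $G$ is solvable. For
general $G$, he used the Becker--Gottlieb transfer to show that the map on
homology is a split surjection. The transfer exists only after suspension,
however, so it can construct homology classes but not bundles over a given
base. Suslin \cite{Suslin} proved the conjecture for the infinite real and
complex linear groups, which takes care of vector bundles whose rank is large
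compared to the dimension of the base. Jones and Westbury \cite{JW} studied the
resulting flat bundles over homology spheres. These results do not reach, for
example, the $\mathrm{SU}(2)$-bundles over spheres of high dimension, which are
classified by the groups $\pi_k S^3$.

In this paper, we will solve the problem for real vector bundles of every rank
(Theorem \ref{thm:vector}) and for principal bundles of all compact and complex
reductive groups (Theorem \ref{thm:main}). In each case \emph{the Chern--Weil
obstruction is the only one}. For any Lie group with finitely many components, we
will show that a bundle with no rational characteristic classes is homologically
flat.

Our method is to fracture the problem. A homologically flat structure is a
section of a fibration $E \to BG$ whose fiber $F$ is nilpotent, so that $F$ is
recovered from Sullivan's arithmetic square \cite{Sullivan,DDK}:
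\begin{equation}\label{eqn:square}
\begin{tikzcd}
F \ar[r] \ar[d] & \prod_p F^\wedge_p \ar[d] \\
F_{\Qb} \ar[r] & \big(\prod_p F^\wedge_p\big)_{\Qb}.
\end{tikzcd}
\end{equation}
Milnor's conjecture says that the top right corner is contractible. For our
purposes it is enough that the fibration with this fiber have a section, and we
will build one (Theorem \ref{thm:model}). The construction rests on the
decomposition of $BG$ by Jackowski, McClure, and Oliver \cite{JMO}. The subgroups
in that decomposition are extensions of finite groups by tori, so Milnor's
conjecture holds for them. There are also only finitely many maps between any two
of their orbits, so the decomposition survives when $G$ is made discrete. The
closest earlier use of this circle of ideas that we know is by Broto, Levi, and
Oliver \cite{BLO}, who build a discrete category modelling $BG^\wedge_p$.

We do not prove Milnor's conjecture itself. It asserts in addition that the
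$p$-adic flat structures we construct are unique, and we prove only that they
exist. Nor do we obtain a sharp criterion for every real group; see Remark
\ref{rmk:other}.

We begin by recalling the homotopy theory we will use. Readers who know it may
proceed to Section \ref{sec:fracture}.

\subsection{Acyclic maps and homological flatness}

All spaces have the homotopy type of CW complexes. Fibers, pullbacks, and lifts
are meant in the homotopical sense. Our Lie groups have finitely many components;
we write $G_0$ for the identity component of $G$ and $\pi = G/G_0$. We identify a
principal $G$-bundle over $X$ with its classifying map $\xi : X \to BG$. It is
\emph{flat} if $\xi$ lifts to $BG^\delta$. Over a manifold, this says that the
bundle has a connection with zero curvature.

\begin{defn}
A map is \emph{acyclic} if its fibers have the integral homology of a point. A
bundle $\xi$ over $X$ is \emph{homologically flat} if there is an acyclic map
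$f : X' \to X$ for which $f^*\xi$ is flat.
\end{defn}

We will use the following standard facts \cite{HH}. Acyclic maps are stable under
pullback. If $f : X' \to X$ is an acyclic map of connected spaces, then $\pi_1 f$
is surjective with perfect kernel. A map $X' \to Y$ factors through $f$ exactly
when it kills this kernel, and the factorization is then unique up to homotopy.
Each perfect normal subgroup $N$ of $\pi_1 X'$ is the kernel of an essentially
unique acyclic map, Quillen's \emph{plus construction} $X' \to (X')^+_N$.

For disconnected groups, we must count twisted classes among the characteristic
classes. The twisted Euler class of an $\mathrm{O}(2k)$-bundle is an example.

\begin{defn}
Let $\xi : X \to BG$ be a bundle, and let $X_0 \to X$ be the pullback of the
finite cover $BG_0 \to BG$. We say that $\xi$ is \emph{rationally trivial} if the
map $H^i(BG_0;\Qb) \to H^i(X_0;\Qb)$ is zero for all $i > 0$.
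\end{defn}

\subsection{Completion, rationalization, and obstructions}\label{sec:tools}

We write $Y^\wedge_p$ and $Y_{\Qb}$ for the Bousfield--Kan completions of $Y$
with respect to $\Fp$ and $\Qb$. We also put $Y^\wedge = \prod_p Y^\wedge_p$ and
$Y_{\Ab} = (Y^\wedge)_{\Qb}$. Here is what we need to know about them.
\begin{enumerate}
\item A mod $p$ homology isomorphism becomes an equivalence after $p$-completion.
If $\tilde H_i(Y;\Fp) = 0$ for $i \leq k$, then $Y^\wedge_p$ is $k$-connected
\cite[I.5.5, I.6.1]{BK}.
\item Both completions may be applied fiberwise to any fibration, naturally for
maps over the base \cite[I.8]{BK}.
\item If $Y$ is nilpotent, then $Y_{\Qb}$ is its rationalization \cite[V.4]{BK},
and $Y$ is the pullback of $Y_{\Qb} \to Y_{\Ab} \leftarrow Y^\wedge$ \cite{DDK}.
No finiteness hypothesis on $Y$ is needed.
\end{enumerate}

Recall that a connected space $\Phi$ is \emph{simple} if $\pi_1\Phi$ acts
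trivially on all of its homotopy groups, including itself. For a fibration over
$X$ with simple fiber $\Phi$, the groups $\pi_i\Phi$ form local systems on $X$.
The obstructions to a section lie in $H^{i+1}(X;\pi_i\Phi)$, and the obstructions
to a vertical homotopy between two sections lie in $H^i(X;\pi_i\Phi)$, for
$i \geq 1$. Our fibrations will all be pulled back from $BG$, so these local
systems will come from $\pi$-modules. For a $\Qb[\pi]$-module $V$ of any
dimension, transfer gives
\begin{equation}\label{eqn:transfer}
H^i(X;V) = \Hom_{\pi}\big(H_i(X_0;\Qb),\, V\big).
\end{equation}

\section{The Fracture of Flat Structures}\label{sec:fracture}

In this section, we will show that rationally trivial bundles are homologically
flat. We first turn this into a lifting problem. We then solve that problem at
each prime and over the rationals, and glue the solutions together.

\subsection{Preliminaries}

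Let $\Bbar G$ be the fiber of $BG^\delta \to BG$. It is the total space of the
universal flat bundle, that is, the homotopy orbit space $G_{hG^\delta}$ for the
translation action of $G^\delta$ on the manifold $G$. The following lemma is
standard; see \cite{Milnor83}.

\begin{lem}\label{lem:fiber}
Let $\tilde G$ be the universal cover of $G_0$. Then
$\Bbar G \simeq \Bbar \tilde G$, and this is a connected space with fundamental
group $\tilde G^\delta$. If $G_0$ is a torus, then $\Bbar G$ has the mod $p$
homology of a point for every prime $p$.
\end{lem}
\begin{proof}
The $G^\delta$-space $G$ is induced from the $G_0^\delta$-space $G_0$. The
latter is the quotient of $\tilde G$ by a discrete normal subgroup acting by deck
transformations. So the three homotopy orbit spaces agree, and the fibration
$\tilde G \to \Bbar\tilde G \to B\tilde G^\delta$ computes the fundamental group.

If $G_0$ is a torus, then $\tilde G = \Rb^r$ is contractible, and $\Bbar G$ is
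the Eilenberg--Mac\,Lane space $K(\Rb^r,1)$. Its integral homology groups in
positive degree are the exterior powers of the rational vector space $\Rb^r$.
These are uniquely divisible, so the reduced mod $p$ homology vanishes.
\end{proof}

We will call $G$ \emph{reductive} if $\tilde G = S \times \Rb^r$ with $S$
semisimple. The group $S$ is then perfect as an abstract group. Its image $N$ in
$G$ is a perfect normal subgroup, and $G_0/N$ is abelian.

\begin{defn}
For reductive $G$, define $E_G = (BG^\delta)^+_N$. Since $N$ dies in
$\pi_1 BG = \pi$, we have a factorization
\[
BG^\delta \to E_G \to BG.
\]
We write $F_G$ for the fiber of the second map.
\end{defn}

\begin{lem}\label{lem:simple}
The space $F_G$ is the product of a simply connected space with $K(\Rb^r,1)$. In
particular, $F_G$ and $(F_G)_{\Qb}$ are simple, and $(F_G)^\wedge$ and
$(F_G)_{\Ab}$ are simply connected.
\end{lem}
\begin{proof}
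The map $\Bbar G \to F_G$ is a pullback of $BG^\delta \to E_G$, so it is acyclic
with the same fiber. Its kernel on $\pi_1$ is therefore a perfect subgroup $Q$ of
$S \times \Rb^r$ which maps onto $N$. Being perfect, $Q$ lies in $S$. The kernel
$Z$ of $S \to N$ is central and $S = QZ$, so $S = [S,S] = [Q,Q] = Q$.

Now $\Bbar G \simeq \Bbar S \times K(\Rb^r,1)$. By uniqueness of the plus
construction, $F_G \simeq (\Bbar S)^+_S \times K(\Rb^r,1)$. This shows that
$H_1(F_G;\Fp) = 0$, so each $p$-completion of $F_G$ is simply connected.
\end{proof}

\begin{lem}\label{lem:lift}
Let $G$ be reductive. A bundle $\xi : X \to BG$ is homologically flat if and only
if it lifts to $E_G$.
\end{lem}
\begin{proof}
Given a lift, let $X'$ be the pullback of $BG^\delta \to E_G$ to $X$. The map
$X' \to X$ is acyclic, and the pullback of $\xi$ to $X'$ is flat.

Conversely, suppose that $f : X' \to X$ is acyclic and $f^*\xi$ is flat. We may
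assume that $X$ is connected. The composite of the holonomy $\pi_1 X' \to G$ with
$G \to \pi$ factors through $\pi_1 X$. So the holonomy sends the kernel of
$\pi_1 f$ into $G_0$, and hence into $N$, since this kernel is perfect. It
follows that $X' \to E_G$ factors through a map $X \to E_G$. This map lifts
$\xi$, because it does so after composition with $f$.
\end{proof}

\subsection{The Flat Model of a Lie Group at a Prime}

In this section, we will construct a flat bundle which mod $p$ homology cannot
tell apart from the universal bundle. For a closed subgroup $P$ of a compact Lie
group $G$, the \emph{Weyl group} of $P$ is $N_G(P)/P$. We start from the
following theorem.

\begin{thm}[Jackowski--McClure--Oliver {\cite[Theorem 2.14]{JMO}}]\label{thm:JMO}
Let $G$ be a compact Lie group and $p$ a prime. There is a $G$-CW complex $A$
with the mod $p$ homology of a point, all of whose isotropy groups are
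$p$-stubborn. In particular, every isotropy group has a torus as its identity
component, and has finite Weyl group.
\end{thm}

We would like to make each orbit in $A$ discrete while keeping the way the orbits
are glued together. For a general $G$-CW complex this makes no sense, since an
attaching map may move continuously along an orbit. The finiteness of the Weyl
groups prevents this from happening.

\begin{lem}\label{lem:finite}
Let $P$ and $Q$ be closed subgroups of a compact Lie group $G$. If $P$ has finite
Weyl group, then the fixed set $(G/Q)^P$ is finite.
\end{lem}
\begin{proof}
The fixed set is a compact submanifold, so it suffices to show that its tangent
spaces are zero. After conjugating $Q$, we may work at the identity coset and
assume that $P \subseteq Q$. Since $P$ is compact, the tangent space there is
$(\mathfrak g/\mathfrak q)^P = \mathfrak g^P/\mathfrak q^P$. Now $\mathfrak g^P$
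is the Lie algebra of the centralizer of $P$, and so lies in the Lie algebra of
$N_G(P)$. By hypothesis this is $\mathfrak p$, which lies in $\mathfrak q$.
Therefore $\mathfrak g^P = \mathfrak q^P$.
\end{proof}

\begin{lem}\label{lem:discretize}
Let $G$ be compact, and let $A$ be a $G$-CW complex whose isotropy groups have
finite Weyl groups. Then there is a $G^\delta$-CW complex $A^\delta$ with a
continuous equivariant bijection $A^\delta \to A$, which has one cell
$(G/P)^\delta \times D^k$ over each cell $G/P \times D^k$ of $A$.
\end{lem}
\begin{proof}
We construct the skeleta $A^\delta_k \to A_k$ by induction. We include in the
inductive hypothesis that this map is a homeomorphism on $P$-fixed sets for every
closed subgroup $P$ with finite Weyl group. For $k = -1$ both spaces are empty.

The attaching map of a cell $G/Q \times D^k$ is determined by a continuous map
$S^{k-1} \to (A_{k-1})^Q$. Since $Q$ has finite Weyl group, this is also a
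continuous map into $(A^\delta_{k-1})^Q$. We use it to attach
$(G/Q)^\delta \times D^k$ to $A^\delta_{k-1}$. Doing this for all $k$-cells
defines $A^\delta_k$.

Now let $P$ have finite Weyl group. The space $(A_k)^P$ is obtained from
$(A_{k-1})^P$ by attaching the spaces $(G/Q)^P \times D^k$. The space
$(A^\delta_k)^P$ is obtained by the same attachments, with the sets $(G/Q)^P$
made discrete. By Lemma \ref{lem:finite} these sets are discrete already, which
completes the induction.
\end{proof}

\begin{thm}\label{thm:model}
Let $G$ be a Lie group and $p$ a prime. There is a flat $G$-bundle
\[
B_p \to BG^\delta \to BG
\]
for which the fiber of the composite has the mod $p$ homology of a point. In
particular, the map $(BG^\delta)^\wedge_p \to BG^\wedge_p$ has a section up to
homotopy.
\end{thm}
\begin{proof}
The inclusion of a maximal compact subgroup is a homotopy equivalence and carries
flat bundles to flat bundles. So we may assume that $G$ is compact. Take $A$ as
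in Theorem \ref{thm:JMO} and define
\[
B_p = (A^\delta)_{hG^\delta},
\]
with its projection to $BG^\delta$. The fiber of $B_p \to BG$ is the total space
of the associated principal bundle. This is $(G \times A^\delta)_{hG^\delta}$,
where $\gamma(g,a) = (g\gamma^{-1},\gamma a)$. The continuous map
$(g,a) \mapsto ga$ is invariant under this action, and so gives a map
\[
\mu : (G \times A^\delta)_{hG^\delta} \to A.
\]
We will show that $\mu$ is a mod $p$ homology isomorphism. This suffices, since
$A$ has the mod $p$ homology of a point.

Homotopy orbits commute with cell attachments and with the union of the skeleta.
By Mayer--Vietoris and induction, we are reduced to the case of a single orbit
$G/P$, with $P$ an isotropy group of $A$. In this case $\mu$ is the map
\[
\big(G \times (G/P)^\delta\big)_{hG^\delta} \simeq G_{hP^\delta} \to G/P.
\]
This is a fiber bundle with fiber $P_{hP^\delta} = \Bbar P$. The identity
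component of $P$ is a torus, so the fiber has the mod $p$ homology of a point by
Lemma \ref{lem:fiber}. The Serre spectral sequence now proves the claim.

Finally, $B_p \to BG$ is a mod $p$ homology isomorphism. It therefore becomes an
equivalence after $p$-completion, and its inverse provides the section.
\end{proof}

\begin{rmk}\label{rmk:injective}
It follows that $H^*(BG;\Fp) \to H^*(BG^\delta;\Fp)$ is injective, and that the
map on homology is surjective. This much is Milnor's theorem \cite{Milnor83}.
Theorem \ref{thm:model} also provides a retraction which is a homomorphism of
algebras over the Steenrod algebra.
\end{rmk}

For reductive $G$, let $E_G^\wedge$, $E_G^{\Qb}$, and $E_G^{\Ab}$ be the
fibrations over $BG$ obtained by applying the constructions of Section
\ref{sec:tools} fiberwise to $E_G$.

\begin{cor}\label{cor:section}
The fibration $E_G^\wedge \to BG$ has a section.
\end{cor}
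\begin{proof}
Apply fiberwise $p$-completion to the map $B_p \to E_G$ over $BG$. The fibers of
the source become contractible, so we get a section of the fiberwise
$p$-completion of $E_G$. Now take the product over all primes.
\end{proof}

\subsection{The Torsion Part of a Classifying Space}

We now construct a universal rationally trivial bundle. Working with this bundle,
rather than with an arbitrary one, will make the rational obstruction groups
vanish.

The ring $H^*(BG_0;\Qb)$ is polynomial on finitely many generators of even
degree. Choose $\pi$-invariant complements $U_i \subseteq H^i(BG_0;\Qb)$ to the
decomposables for $i > 0$, and let $V_i$ be the dual of $U_i$. By
(\ref{eqn:transfer}), the inclusion of $U_i$ defines a class
$v_i \in H^i(BG;V_i)$. Together, these classes give a map
\[
v : BG \to K = \Big(\prod_i K(V_i,i)\Big)_{h\pi}
\]
over $B\pi$. On fibers, $v$ is the rationalization of $BG_0$.

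\begin{defn}
The \emph{torsion part} $B_\tau G$ of $BG$ is the pullback of the zero section
of $K$:
\[
\begin{tikzcd}
B_\tau G \ar[r] \ar[d] & B\pi \ar[d, "0"] \\
BG \ar[r, "v"'] & K.
\end{tikzcd}
\]
\end{defn}

\begin{lem}\label{lem:torsion}
Every rationally trivial bundle $\xi : X \to BG$ lifts to $B_\tau G$.
Furthermore, $H^i(B_\tau G;V) = 0$ for all $i > 0$ and every $\Qb[\pi]$-module
$V$.
\end{lem}
\begin{proof}
A lift exists when all the classes $\xi^* v_i$ vanish. By (\ref{eqn:transfer})
this may be checked on $X_0$, where it holds by hypothesis.

The cover $(B_\tau G)_0$ is the fiber of the rationalization of the simply
connected space $BG_0$. By the Serre spectral sequence, it has the rational
homology of a point. The second claim now follows from (\ref{eqn:transfer}).
\end{proof}

\subsection{The Fracture Square}

By Lemma \ref{lem:simple}, the fiber $F_G$ is nilpotent. So (\ref{eqn:square})
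gives a pullback square of fibrations over $BG$:
\[
\begin{tikzcd}
E_G \ar[r] \ar[d] & E_G^\wedge \ar[d] \\
E_G^{\Qb} \ar[r] & E_G^{\Ab}.
\end{tikzcd}
\]
We have a section of the top right corner over the whole of $BG$. What remains of
the lifting problem is therefore purely rational.

\begin{prop}\label{prop:glue}
Let $G$ be reductive and $\xi : X \to BG$ a bundle. Suppose that
\begin{enumerate}
\item $\xi$ lifts to $E_G^{\Qb}$, and
\item $H^i\big(X;\pi_i (F_G)_{\Ab}\big) = 0$ for all $i > 0$.
\end{enumerate}
Then $\xi$ lifts to $E_G$.
\end{prop}
\begin{proof}
We have a lift to $E_G^{\Qb}$ by (1), and a lift to $E_G^\wedge$ by Corollary
\ref{cor:section}. By (2), their images in $E_G^{\Ab}$ are vertically homotopic.
The two lifts and the homotopy define a lift to the pullback $E_G$.
\end{proof}

We can now prove the main theorem for principal bundles.

\begin{thm}\label{thm:main}
Let $G$ be a Lie group with finitely many components, and let $\xi$ be a
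principal $G$-bundle over any CW complex.
\begin{enumerate}
\item If $\xi$ is rationally trivial, then it is homologically flat.
\item If $G$ is compact or complex reductive, then the converse holds as well.
Furthermore, $B_\tau G$ is a retract of $E_G$ over $BG$, up to homotopy.
\end{enumerate}
\end{thm}
\begin{proof}
Suppose first that $G$ is reductive. The homotopy groups of $(F_G)_{\Qb}$ and
$(F_G)_{\Ab}$ are $\Qb[\pi]$-modules. By Lemma \ref{lem:torsion}, the cohomology
of $B_\tau G$ with these coefficients vanishes in positive degrees. So both
hypotheses of Proposition \ref{prop:glue} hold for $B_\tau G \to BG$, and we
obtain a map
\[
s : B_\tau G \to E_G
\]
over $BG$. Lemmas \ref{lem:torsion} and \ref{lem:lift} now give (1). For general
$G$, we reduce the structure group to a maximal compact subgroup, which is
reductive.

Now let $G$ be compact or complex reductive. Then every class in
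$H^*(BG_0;\Cb)$ comes from an invariant polynomial. By Chern--Weil theory, the
universal flat bundle is rationally trivial \cite{Dupont,Milnor83}. Rational
triviality descends along an acyclic map $X' \to X$, since $X'_0 \to X_0$ is
again acyclic. This proves the converse to (1).

In particular, $E_G \to BG$ is rationally trivial, and so lifts to a map
$q : E_G \to B_\tau G$. Both $qs$ and the identity are lifts of
$B_\tau G \to BG$ through the fibration $B_\tau G \to BG$. The fiber of this
fibration is $\prod_i K(V_i,i-1)$, which is connected, simple, and rational. By
Lemma \ref{lem:torsion}, the two lifts are vertically homotopic.
\end{proof}

The groups $\pi_k E_G$ are the unstable algebraic $K$-groups of $G$. Suslin
\cite{Suslin} determined their torsion for the infinite linear groups. We get a
direct summand of the same form for each individual group.

\begin{cor}\label{cor:K}
Let $G$ be a simply connected semisimple group, either compact or complex. For
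$k \geq 2$, the image of $\pi_k (BG^\delta)^+ \to \pi_{k-1} G$ is exactly the
torsion subgroup. Moreover, $\pi_k (BG^\delta)^+$ has a direct summand isomorphic
to
\[
\Tors(\pi_{k-1}G) \oplus (\pi_k G \otimes \Qb/\Zb).
\]
\end{cor}
\begin{proof}
The fiber sequence $B_\tau G \to BG \to BG_{\Qb}$ gives an exact sequence
\[
0 \to \pi_k G \otimes \Qb/\Zb \to \pi_k B_\tau G \to \Tors(\pi_{k-1}G) \to 0.
\]
It splits because the left term is divisible. Now apply Theorem
\ref{thm:main}(2).
\end{proof}

\begin{ex}
For every $k \geq 5$, the group $\pi_{k-1}S^3$ is a direct summand of
$\pi_k (B\SL_2(\Cb)^\delta)^+$.
\end{ex}

\section{Flat Vector Bundles}

In this section, we will treat real vector bundles. Theorem \ref{thm:main} is
not sharp for bundles of even rank, since a flat bundle may have non-zero
rational Euler class. Once we allow this class, the universal base has rational
homology in one positive degree. Each hypothesis of Proposition \ref{prop:glue}
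then meets one possible obstruction, and we will remove both.

\subsection{Stability and Preliminaries}

For $m \geq 2$, write
\[
F_m \to E_m \to B_m
\]
for the fiber sequence $F_G \to E_G \to BG$ with $G = \SL_m(\Rb)$. All three
spaces are simply connected, and $B_m \simeq B\mathrm{SO}(m)$. The homology of
$E_m$ is that of the discrete group $\SL_m(\Rb)$. We choose the plus
constructions compatibly with the inclusions $\SL_m \subseteq \SL_{m+1}$, and
write $E_\infty \to B_\infty$ for the colimit. We will use two theorems about
these spaces.

\begin{thm}[Suslin \cite{Suslin}]\label{thm:Suslin}
The map $E_\infty \to B_\infty$ is a mod $p$ homology isomorphism for every prime
$p$.
\end{thm}

\begin{thm}[Schlichting \cite{Schlichting}, following Hutchinson--Tao \cite{HT}]\label{thm:stability}
For $m \geq 3$, the group $H_i(E_m,E_{m-1};\Zb)$ vanishes when $i < m$. When
$i = m$, it is the Milnor--Witt $K$-group $K^{MW}_m(\Rb)$.
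\end{thm}

By a theorem of Morel \cite{Morel}, $K^{MW}_m(\Rb)$ is the fiber product of the
Milnor $K$-group $K^M_m(\Rb)$ and the $m^{\text{th}}$ power $I^m(\Rb)$ of the
fundamental ideal of the Witt ring, taken over $K^M_m(\Rb)/2$. Here
$I^m(\Rb) \cong \Zb$, and $K^M_m(\Rb)$ is the sum of $\Zb/2$ and a divisible
group \cite{Milnor70}. So $K^{MW}_m(\Rb)$ is the sum of $\Zb$ and a divisible
group. All we will need from this is that
\begin{equation}\label{eqn:rank}
H_m(E_m,E_{m-1};\Fp) \cong \Fp
\end{equation}
for every prime $p$.

\subsection{The Tangent Bundle of an Even Sphere}

Fix an even integer $n \geq 2$. The map $B_n \to B_{n+1}$ is the universal
oriented $n$-sphere bundle, and the inclusion $S^n \to B_n$ of a fiber classifies
the tangent bundle of $S^n$. The pair $(B_{n+1},B_n)$ is therefore $n$-connected,
and its homology in degree $n+1$ is $\Zb$. The Euler class $e \in H^n(B_n)$ takes
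the value $2$ on the fiber. So its coboundary is $\pm 2U$, where
$U \in H^{n+1}(B_{n+1},B_n)$ is the Thom class.

\begin{lem}\label{lem:onto}
The map $H_{n+1}(E_{n+1},E_n;\Zb) \to H_{n+1}(B_{n+1},B_n;\Zb) = \Zb$ is
surjective. With coefficients in $\Fp$, it is an isomorphism.
\end{lem}
\begin{proof}
Suppose that the image lies in $p\Zb$ for some prime $p$. Since
$H_n(E_{n+1},E_n;\Zb) = 0$, the Thom class $U$ then pulls back to zero in
$H^{n+1}(E_{n+1},E_n;\Fp)$.

If $p = 2$, it follows that the Stiefel--Whitney class $w_{n+1}$ vanishes on
$E_{n+1}$. This contradicts Remark \ref{rmk:injective}.

If $p$ is odd, it follows that the Euler class in $H^n(\SL_n(\Rb)^\delta;\Fp)$
has zero coboundary, and so extends to $\SL_{n+1}(\Rb)^\delta$. The extension is
fixed by conjugation with $\mathrm{diag}(-1,1,\ldots,1,-1)$, which is an inner
automorphism. On $\SL_n(\Rb)$ this automorphism is conjugation by a reflection,
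which changes the sign of the Euler class. So the Euler class is zero in
$H^n(\SL_n(\Rb)^\delta;\Fp)$, and this again contradicts Remark
\ref{rmk:injective}.

The map is therefore surjective. It remains so mod $p$, where both sides are one
dimensional by (\ref{eqn:rank}).
\end{proof}

This lemma has two consequences, one for each hypothesis of Proposition
\ref{prop:glue}.

\begin{prop}\label{prop:sphere}
The tangent bundle $S^n \to B_n$ lifts to $E_n$.
\end{prop}
\begin{proof}
Both $(E_{n+1},E_n)$ and $(B_{n+1},B_n)$ are pairs of simply connected spaces
with no relative homology in degrees at most $n$. By the relative Hurewicz
theorem and Lemma \ref{lem:onto}, the left map in the following square is
surjective:
\[
\begin{tikzcd}
\pi_{n+1}(E_{n+1},E_n) \ar[r, "\partial"] \ar[d, two heads] & \pi_n E_n \ar[d] \\
\pi_{n+1}(B_{n+1},B_n) \ar[r, "\partial"'] & \pi_n B_n.
\end{tikzcd}
\]
The bottom map sends a generator to the tangent bundle.
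\end{proof}

\begin{prop}\label{prop:connected}
The space $(F_n)_{\Ab}$ is $n$-connected.
\end{prop}
\begin{proof}
Take homology with coefficients in $\Fp$, and let $i \leq n$. Consider the
following diagram with exact rows:
\[
\begin{tikzcd}[column sep = small]
H_{i+1}(E_{n+1}) \ar[r] \ar[d, "a"] & H_{i+1}(E_{n+1},E_n) \ar[r] \ar[d, "b"] &
H_i(E_n) \ar[r] \ar[d, "c"] & H_i(E_{n+1}) \ar[d, "d"] \\
H_{i+1}(B_{n+1}) \ar[r] & H_{i+1}(B_{n+1},B_n) \ar[r] & H_i(B_n) \ar[r] &
H_i(B_{n+1}).
\end{tikzcd}
\]
The map $a$ is surjective by Remark \ref{rmk:injective}. The map $b$ is injective
by Theorem \ref{thm:stability} and Lemma \ref{lem:onto}. Theorem
\ref{thm:stability} also gives $H_{i+1}(E_\infty,E_{n+1}) = 0$, so
$H_i(E_{n+1})$ injects into $H_i(E_\infty)$. By Theorem \ref{thm:Suslin}, it
follows that $d$ is injective. The four lemma now shows that $c$ is injective.

Since $H_*(E_n) \to H_*(B_n)$ is surjective in all degrees, we conclude that
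$H_j(B_n,E_n) = 0$ for $j \leq n+1$. As $B_n$ is simply connected, the Serre
spectral sequence gives $\tilde H_i(F_n) = 0$ for $i \leq n$. So each
$(F_n)^\wedge_p$ is $n$-connected. The same is then true of their product and of
its rationalization.
\end{proof}

\subsection{The Converse to the Chern--Weil Theorem}

\begin{thm}\label{thm:vector}
A real vector bundle over a CW complex is homologically flat if and only if its
rational Pontryagin classes vanish.
\end{thm}
\begin{proof}
The condition is necessary by Chern--Weil theory, since an acyclic map is an
isomorphism on cohomology.

For the converse, let $n$ be the rank. If $n$ is odd, then the Pontryagin classes
generate $H^*(B\mathrm{SO}(n);\Qb)$, and we may apply Theorem \ref{thm:main} to
$\mathrm{O}(n)$.

Suppose then that $n$ is even. We may take the structure group to be the
reductive group $G$ of real matrices with determinant $\pm 1$. Its identity
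component is $\SL_n(\Rb)$, and $F_G = F_n$. Let $T$ be the fiber of
\[
(p_1,\ldots,p_{n/2}) : BG \to \prod_{k=1}^{n/2} K(\Qb,4k).
\]
Every bundle satisfying our condition is pulled back from $T$. By Lemma
\ref{lem:lift}, it will suffice to lift $T \to BG$ to $E_G$.

The ring $H^*(B_n;\Qb)$ is free over the polynomial ring
$\Qb[p_1,\ldots,p_{n/2}]$, with basis $1$ and $e$. By the Eilenberg--Moore
spectral sequence, $H^*(T_0;\Qb)$ has basis $1$ and $e$. The tangent bundle of
$S^n$ is stably trivial, so it lifts to a map $S^n \to T_0$. This map is a
rational homology isomorphism, since the Euler number is $2$. Let
$t : S^n \to T$ be its composite with the projection. For every
$\Qb[\pi]$-module $V$, equation (\ref{eqn:transfer}) now tells us that
\begin{itemize}
\item $H^i(T;V) = 0$ for $i \neq 0, n$, and
\item $t^* : H^n(T;V) \to H^n(S^n;V)$ is injective.
\end{itemize}
We can now check the two hypotheses of Proposition \ref{prop:glue}.
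\begin{enumerate}
\item There is a lift to $E_G^{\Qb}$ over the $(n-1)$-skeleton of $T$. Let
$o \in H^n(T;\pi_{n-1}(F_n)_{\Qb})$ be its obstruction class. Give $S^n$ its cell
structure with two cells, and make $t$ cellular. Then $t^*o$ is the obstruction
to lifting the tangent bundle of $S^n$ to $E_G^{\Qb}$. It involves no choices,
since the fiber is connected and simple, and it vanishes by Proposition
\ref{prop:sphere}. Therefore $o = 0$. All later obstruction groups are zero, so
there is a lift over the whole of $T$.
\item The group $H^i(T;\pi_i(F_n)_{\Ab})$ vanishes for $0 < i \leq n$ by
Proposition \ref{prop:connected}. It vanishes for $i > n$ because its
coefficients form a $\Qb[\pi]$-module. \qedhere
\end{enumerate}
\end{proof}

\begin{rmk}\label{rmk:other}
For groups such as $\mathrm{Sp}_{2n}(\Rb)$, many rational characteristic classes
survive on flat bundles. Theorem \ref{thm:main}(1) applies to these groups, but
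we have no necessary and sufficient condition for them. The proof above works
because the Euler class lies in a degree where the completed fiber is controlled
by stability, and in general we lack this control.
\end{rmk}

\subsection{Prescribing the Cheeger--Simons Classes}

A flat unitary bundle has secondary classes
$\hat c_k \in H^{2k-1}(X;\Rb/\Zb)$, defined by Cheeger and Simons \cite{CS}. They
are natural, and with a suitable choice of sign their Bocksteins are the integral
Chern classes: $\beta \hat c_k = c_k$. Cheeger and Simons asked whether these
classes always take rational values. We show that among rational values, the
Bockstein relation is the only constraint.

\begin{prop}
Let $\xi$ be a complex vector bundle of rank $n$ over $X$. For $1 \leq k \leq n$,
let $u_k \in H^{2k-1}(X;\Qb/\Zb)$ satisfy $\beta u_k = c_k(\xi)$. Then there is
an acyclic map $f : X' \to X$ and a flat unitary structure on $f^*\xi$ for which
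$\hat c_k$ is the image of $f^*u_k$, for all $k$.
\end{prop}
\begin{proof}
We define $B_\tau \mathrm{U}(n)$ using the Chern classes as generators. Since
$K(\Qb/\Zb,2k-1)$ is the fiber of $K(\Zb,2k) \to K(\Qb,2k)$, we have a pullback
square
\[
\begin{tikzcd}
B_\tau \mathrm{U}(n) \ar[r, "(z_k)"] \ar[d] & \prod_k K(\Qb/\Zb,2k-1) \ar[d, "\beta"] \\
B\mathrm{U}(n) \ar[r, "(c_k)"'] & \prod_k K(\Zb,2k).
\end{tikzcd}
\]
Our data therefore give a lift $X \to B_\tau \mathrm{U}(n)$ of $\xi$ which pulls
$z_k$ back to $u_k$.

By Theorem \ref{thm:main}, the bundle over $B_\tau \mathrm{U}(n)$ becomes flat
along an acyclic map $Y \to B_\tau \mathrm{U}(n)$. The space $Y$ has no real
cohomology in positive degrees, so the Bockstein
$H^{2k-1}(Y;\Rb/\Zb) \to H^{2k}(Y;\Zb)$ is injective. Both $\hat c_k$ and the
image of $z_k$ have Bockstein $c_k$, so they are equal on $Y$. We may now take
$X'$ to be the pullback of $Y$ to $X$.
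\end{proof}

\subsection{Manifolds with flat tangent bundle}

So far the space $X'$ has been an arbitrary complex. When $X$ is a manifold of
high dimension, the following theorem lets us take $X'$ to be a manifold too. A
group is \emph{locally perfect} if each of its finite subsets lies in a finitely
generated perfect subgroup.

\begin{thm}[Hausmann--Vogel \cite{HV}]\label{thm:HV}
Let $N$ be a locally perfect normal subgroup of $\pi_1 Y$. Let $M$ be a closed
connected smooth manifold of dimension at least five, with a map $M \to Y^+_N$.
Then there is a smooth cobordism $W$ from a closed manifold $M'$ to $M$ such that
$M \to W$ is a homotopy equivalence, $M' \to W$ is acyclic, and the composite
$M' \to W \simeq M \to Y^+_N$ lifts to $Y$.
\end{thm}

\begin{cor}
Let $M$ be a closed connected smooth manifold of dimension $n \geq 5$. The
following are equivalent:
\begin{enumerate}
\item The rational Pontryagin classes of $M$ vanish.
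\item There is a closed smooth manifold $M'$ whose tangent bundle has a flat
connection, and an acyclic map $f : M' \to M$ with $f^*TM \cong TM'$.
\end{enumerate}
\end{cor}
\begin{proof}
Chern--Weil theory shows that (2) implies (1). Assume (1), and let $G$ be the
group of real $n \times n$ matrices of determinant $\pm 1$. Dividing the holonomy
by the $n^{\text{th}}$ root of the absolute value of its determinant turns any
flat linear structure into a flat $G$-structure on an isomorphic bundle. So by
Theorem \ref{thm:vector} and Lemma \ref{lem:lift}, the tangent bundle of $M$
lifts to $E_G$.

The group $\SL_n(\Rb)$ is locally perfect. Indeed, any finite subset lies in the
group generated by the elementary matrices over some finitely generated subring
of $\Rb$, and for $n \geq 3$ this group is finitely generated and perfect. So
Theorem \ref{thm:HV} gives a cobordism $W$ and an acyclic map
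$f : M' \to W \simeq M$ for which $f^*TM$ is flat.

Since $\chi(W,M') = 0$, there is a nowhere vanishing vector field on $W$ which
points inward along $M'$ and outward along $M$. The quotient of $TW$ by this
vector field restricts to $TM'$ and to $TM$ on the two ends. As $W$ deformation
retracts onto $M$, we conclude that $TM' \cong f^*TM$.
\end{proof}

\begin{ex}
Taking $M = S^n$, we find a smooth integral homology sphere with flat tangent
bundle in every dimension $n \geq 5$. When $n$ is even, its Euler characteristic
is $2$. The first closed manifolds with flat tangent bundle and non-zero Euler
characteristic were constructed by Smillie \cite{Smillie}. As in his examples,
there is no reason for our connections to be torsion-free, so these manifolds do
not bear on Chern's conjecture about affine manifolds.
\end{ex}

\end{document}
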